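\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbI}{{\mathbb{I}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\bP}{{\mathbf{P}}}
\newcommand{\bE}{{\mathbf{E}}}
\newcommand{\bo}{{\boldsymbol{\omega}}}
\newcommand{\Cap}{\operatorname{cap}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Cap}{\operatorname{cap}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Almost periodic Jacobi matrices with a prescribed spectrum]
{Almost periodic Jacobi matrices with a prescribed singular spectrum}
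\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the uniformly perfect sets $E\subset\bbR$ that are spectra of almost periodic Jacobi matrices with a finite--dimensional hull and zero Lyapunov exponent on $E$. The criterion involves only the lengths and the labels of the gaps, and $E$ may have Lebesgue measure zero. When it holds, almost every point of an infinite--dimensional torus gives such a matrix, and no matrix in its hull has an eigenvalue. For real Julia sets this yields a family of limit periodic matrices parametrized by almost all of the torus. It also solves the inverse spectral problem for H\"older quasi-periodic matrices in this class. In particular, the Fibonacci Hamiltonian is isospectral to a quasi-periodic Jacobi matrix with H\"older continuous coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Let
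$$
E=[-1,1]\setminus\bigcup_{k\ge1}(a_k,b_k),\qquad \ell_k=b_k-a_k,
$$
be a compact set with gaps $(a_k,b_k)$. The case of finitely many gaps is classical, and we leave it aside. The set $E$ is {\it uniformly perfect} if there is $c_E>0$ such that
\begin{equation}\label{up}
\forall x\in E,\ \forall r\in(0,2]\quad \exists y\in E:\quad c_Er\le|y-x|\le r.
\end{equation}
Homogeneous sets, real Julia sets and dynamically defined Cantor sets have this property. Let $g$ be the Green's function of $\bar\bbC\setminus E$ with pole at infinity, and let $\omega$ be the equilibrium measure of $E$. The {\it label} and the {\it height} of the $k$-th gap are
$$
\omega_k=\omega([-1,a_k]),\qquad h_k=\max_{[a_k,b_k]}g .
$$

We consider Jacobi matrices
$$
J|n\rangle=p_n|n-1\rangle+q_n|n\rangle+p_{n+1}|n+1\rangle,\qquad p_n\ge0,
$$
in $l^2(\bbZ)$. Let $S|n\rangle=|n+1\rangle$ and, following \cite{PVY}, put
$$
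\rho_J(n)=\|S^{-n}JS^n-J\|.
$$
The matrix $J$ is almost periodic if $\bbZ$ is totally bounded in the pseudometric $\rho_J(n-m)$. The norm closure of its shifts is its {\it hull}. We say that a pseudometric on $\bbZ$ has {\it finite dimension} if, for some $C$ and $D$ and all $\epsilon\in(0,1]$, the set $\bbZ$ is covered by $C\epsilon^{-D}$ balls of radius $\epsilon$.

\smallskip
\noindent{\bf Example.} If $p_n=P(n\theta)$ and $q_n=Q(n\theta)$, where $P,Q$ are H\"older functions on a torus $\bbT^r$, then $\rho_J$ has finite dimension. The same holds if $J$ is approximated by matrices of period $d^m$ with an error $C\kappa^m$, $\kappa<1$, as in \cite{PVY}.
\smallskip

By the Thouless formula, if the Lyapunov exponent of an almost periodic matrix vanishes on its spectrum $E$, then its density of states is $\omega$. We ask which sets $E$ carry such matrices, and how many they carry.

The answer is given by a second pseudometric, which depends on $E$ alone. Let $\bbT=\bbR/\bbZ$ and let $|t|_\bbT$ be the distance from $t$ to $\bbZ$. Let $\bbT^\infty$ be the product of circles, one for each gap, with its Haar measure. This is the group of characters of the fundamental group of $\bar\bbC\setminus E$. Put $\bo=(\omega_k)\in\bbT^\infty$ and
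$$
\rho(\beta)=\sup_k\ell_k|\beta_k|_\bbT,\quad\beta\in\bbT^\infty;\qquad\quad \rho_E(n)=\rho(n\bo).
$$
The metric $\rho$ defines the product topology. Let $H$ be the closure of $\bbZ\bo$ in $\bbT^\infty$.

\begin{theorem}\label{main}
Let $E$ be uniformly perfect. The following are equivalent.
\begin{itemize}
\item[(i)] There is a Jacobi matrix $J$ with spectrum $E$ and density of states $\omega$ such that $\rho_J$ has finite dimension.
\item[(ii)] $\rho_E$ has finite dimension.
\end{itemize}
If they hold, there are a measurable family $J(\alpha)$, $\alpha\in\bbT^\infty$, with $J(\alpha+\bo)=S^{-1}J(\alpha)S$, a number $\gamma>0$ and a set $\cA\subset\bbT^\infty$ of full measure with the following properties. Here $\alpha\in\cA$, $J=J(\alpha)$ and $C=C(\alpha)$.
\begin{itemize}
\item[a)] $J$ has spectrum $E$, density of states $\omega$ and Lyapunov exponent $g$. Moreover,
$$
C^{-1}\le p_{m+1}\cdots p_{m+n}/(\Cap E)^n\le C,\qquad m\in\bbZ,\ n\ge1.
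$$
\item[b)] $C^{-1}\rho_E^4\le\rho_J\le C\rho_E^\gamma$. Thus $J$ is almost periodic, and its hull is isomorphic to $H$.
\item[c)] $\langle n|\chi_I(J)|n\rangle\le C|I|^\gamma$ for all $n$ and all intervals $I$. Thus no matrix in the hull has an eigenvalue. If $|E|=0$, all of them have purely singular continuous spectrum.
\item[d)] The map $\alpha\mapsto J(\alpha)$ is one--to--one on $\cA$. For $\alpha,\alpha'\in\cA$, the hulls of $J(\alpha)$ and $J(\alpha')$ coincide if and only if $\alpha-\alpha'\in H$.
\end{itemize}
\end{theorem}

Peherstorfer, Volberg and Yuditskii \cite{PVY} constructed limit periodic matrices on sets obtained by composing sufficiently expanding polynomials. They posed the problem of describing the limit periodic matrices with such a spectrum, or natural subclasses of them. The first corollary gives the generic part of the description, with no assumption of expansion.

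\begin{corollary}\label{poly}
Let $T_1,T_2,\dots$ be real polynomials of degrees $d_m\ge2$ such that
$$
T_m^{-1}[-1,1]\subset[-1,1],\qquad T_m(\pm1)\in\{-1,1\},\qquad\sup_m\max_{[-1,1]}|T_m|<\infty .
$$
Then $E=\bigcap_m(T_m\circ\dots\circ T_1)^{-1}[-1,1]$ is uniformly perfect and satisfies {\rm(ii)}. For every $\alpha\in\cA$ the matrix $J(\alpha)$ is limit periodic. If all critical values lie outside $[-1,1]$, its hull is $\bbI=\varprojlim\bbZ/d_1\cdots d_m\bbZ$.
\end{corollary}

The choice $T_m=T$ gives real Julia sets. The next three statements concern quasi-periodic matrices. We call $J$ {\it H\"older quasi-periodic with frequency $\theta\in\bbT^r$} if $p_n=P(n\theta)$ and $q_n=Q(n\theta)$ with H\"older functions $P>0$ and $Q$ on $\bbT^r$. The numbers $1,\theta_1,\dots,\theta_r$ are assumed rationally independent.

\begin{corollary}\label{qp}
A uniformly perfect set $E$ is the spectrum of a H\"older quasi-periodic matrix with frequency $\theta$ and zero Lyapunov exponent on $E$ if and only if
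$$
\omega_k=\langle m_k,\theta\rangle \bmod 1,\qquad \ell_k\le C|m_k|^{-\gamma}
$$
for some $m_k\in\bbZ^r$ and some $C,\gamma>0$.
\end{corollary}

\begin{corollary}\label{comb}
Let $\theta\in\bbT$ satisfy $|m\theta|_\bbT\ge c/|m|$, and let $0\le H_m\le C/|m|$, $m\in\bbZ\setminus\{0\}$, be arbitrary. There is a H\"older quasi-periodic matrix with frequency $\theta$ and zero Lyapunov exponent on its spectrum, for which the gap with label $m\theta \bmod 1$ has height $H_m$ (and is closed if $H_m=0$). If also $H_m\ge c/|m|$, the spectrum has measure zero and is purely singular continuous for every phase.
\end{corollary}

\begin{corollary}\label{fib}
Let $\lambda>0$ and $\theta=(\sqrt5-1)/2$. There is a H\"older quasi-periodic matrix with frequency $\theta$ that has the same spectrum and the same density of states as the Fibonacci Hamiltonian $S+S^*+\lambda\chi_{[1-\theta,1)}(n\theta \bmod 1)$.
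\end{corollary}

\noindent{\bf Remarks.} 1) Sodin and Yuditskii \cite{SY} proved that on a homogeneous set all reflectionless matrices are almost periodic and form the torus $\bbT^\infty$. Their method rests on the Widom condition $\sum h_k<\infty$, which forces $|E|>0$, and on the Direct Cauchy Theorem. Without the latter there may be no almost periodic reflectionless matrix at all \cite{VY}; see \cite{DLS} for recent work on this theory. The Widom condition fails for expanding Julia sets, for the Fibonacci spectrum, and for $H_m\asymp1/|m|$.

\medskip
2) For sets of measure zero, Kr\"uger and Simon \cite{KS} proposed to take the almost periodic regular matrices with spectrum $E$ as the isospectral torus; see also \cite{Al}, and \cite{Man} for a numerical study. The inverse constructions of such matrices that we know of come from polynomial renormalization \cite{BBM,BGH,Kn,PVY}. Absence of eigenvalues in a whole hull of this kind was proved in \cite{ELY} for $z^2-\lambda$, $\lambda>3$. Theorem \ref{main} uses no self-similarity of $E$.

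\medskip
3) Other inverse results for quasi-periodic and limit periodic operators concern different regimes. In \cite{DG} the gaps are exponentially small and the spectrum is absolutely continuous. In \cite{Pos} Cantor sets are realized as spectra of exponentially localized operators.

\medskip
Let us outline the proof. We fill in all but $N$ gaps and put Haar measure on the resulting finite gap torus. The derivative of a Jacobi coefficient along the $k$-th circle is controlled by the spectral measure near the $k$-th gap (Section 2). The spectral measure can concentrate only if many Dirichlet eigenvalues are close to ends of their gaps. A determinant estimate shows that strong concentration on an interval has probability smaller than any power of its length (Section 3). This gives a H\"older estimate for translations in $L^s(\bbT^\infty)$, uniformly in $N$, in which $s$ times the H\"older exponent is as large as we please. On a coset of the finite--dimensional group $H$, Kolmogorov's chaining argument turns it into a uniform estimate (Section 4).

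\section{The finite gap torus}

Put $E_N=[-1,1]\setminus\bigcup_{k\le N}(a_k,b_k)$. Let $g_N$ be its Green's function and $\bo_N$ the vector of its labels, completed by zeros. Let $w_k=w_{k,N}$, $k\le N$, be the harmonic measure of $E_N\cap[b_k,1]$ in $\bar\bbC\setminus E_N$. Thus
\begin{equation}\label{norm}
\int_{a_j}^{b_j}w_k'(x)\,dx=\delta_{jk}.
\end{equation}
Put $R(z)=(z^2-1)\prod_{j\le N}(z-a_j)(z-b_j)$, with $\sqrt R\sim z^{N+1}$ at infinity. On the gaps, the functions $w_k'$ form a basis of the space
$$
\mathcal W=\{Q/\sqrt R:\ Q\text{ is a real polynomial},\ \deg Q<N\},
$$
and $g_N'$ is a monic polynomial of degree $N$ divided by $\sqrt R$.

For a Jacobi matrix $J$ let $G_{mn}(z)=\langle m|(J-z)^{-1}|n\rangle$ and $G=G_{00}$, and let $\mu_n$ be the spectral measure of $|n\rangle$. Let $r_\pm(z,n)=\langle n|(J_\pm(n)-z)^{-1}|n\rangle$, where $J_+(n)$ and $J_-(n)$ are the restrictions of $J$ to the sites $\ge n$ and $\le n$. Then
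\begin{equation}\label{split}
-1/G(z)=z-q_0+p_1^2r_+(z,1)+p_0^2r_-(z,-1).
\end{equation}

We use the following classical facts \cite{SY,Te,CSZ}. Consider the matrices with spectrum $E_N$ that are reflectionless, that is, $p_1^2r_+(x+i0,1)\overline{r_-(x+i0,0)}=1$ a.e.\ on $E_N$. They are parametrized by divisors
$$
\{(x_j,\varepsilon_j)\}_{j\le N},\qquad x_j\in[a_j,b_j],\quad\varepsilon_j=\pm1,
$$
the two signs being identified at the ends of a gap. We have
\begin{equation}\label{G}
G(z)=-\frac{\prod_j(z-x_j)}{\sqrt{R(z)}} .
\end{equation}
If all $x_j$ are interior points, then $x_j$ is a pole of $r_+(z,1)$ for $\varepsilon_j=1$ and of $r_-(z,-1)$ for $\varepsilon_j=-1$, and
\begin{equation}\label{diff}
p_1^2r_+(z,1)-p_0^2r_-(z,-1)=\sum_j\frac{\varepsilon_j}{G'(x_j)(x_j-z)} .
\end{equation}
The Abel map
\begin{equation}\label{abel}
\alpha_k=\frac12\sum_{j\le N}\varepsilon_j\bigl(w_k(x_j)-w_k(a_j)\bigr)\ \bmod1
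\end{equation}
is a real analytic diffeomorphism from the torus of divisors onto $\bbT^N$. If $J_N(\alpha)$ denotes the matrix with image $\alpha$, then $S^{-1}J_N(\alpha)S=J_N(\alpha+\bo_N)$.

We regard functions on $\bbT^N$ as functions on $\bbT^\infty$, and write $\bP$ and $\bE$ for Haar measure and its mean. Define the smooth functions
\begin{equation}\label{uv}
u_N(\alpha)=\sum_{j\le N}\varepsilon_jg_N(x_j),\qquad
v_N(\alpha)=\sum_{j\le N}\Bigl(\frac{a_j+b_j}2-x_j\Bigr).
\end{equation}
For a measure $\mu$ that does not charge the $k$-th gap, put
$$
\Phi_k(\mu)=\int_{a_k}^{b_k}\!\int\frac{d\mu(t)}{|t-x|}\,dx .
$$

\begin{lemma}\label{deriv}
The coefficients of $J_N(\alpha)$ satisfy
\begin{equation}\label{coef}
q_0=v_N(\alpha),\qquad p_1^2=(\Cap E_N)^2\,e^{u_N(\alpha)-u_N(\alpha+\bo_N)} .
\end{equation}
For $f=u_N$ and for $f=v_N$ we have, almost everywhere,
\begin{equation}\label{grad}
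|\partial f/\partial\alpha_k|\le\Phi_k(\mu_{-1}+2\mu_0+\mu_1).
\end{equation}
\end{lemma}

\begin{proof}
The formula for $q_0$ is the expansion of \eqref{G} at infinity. Let $\{(\tilde x_j,\tilde\varepsilon_j)\}$ be the divisor of $J_N(\alpha+\bo_N)$. By continuity we may assume that all $x_j,\tilde x_j$ are interior. The function $\Psi=p_1^2r_+(z,1)r_-(z,0)$ is unimodular on $E_N$, and $\Psi\sim p_1^2z^{-2}$ at infinity. The finite zeros of $r_+(z,1)$ and $r_-(z,0)$ are the poles of $r_+(z,2)$ and $r_-(z,-1)$, respectively. So the divisor of $\Psi$ in $\bbC\setminus E_N$ is $\sum\tilde\varepsilon_j[\tilde x_j]-\sum\varepsilon_j[x_j]$, and
$$
-\log|\Psi(z)|=2g_N(z)+\sum_j\tilde\varepsilon_jg_N(z,\tilde x_j)-\sum_j\varepsilon_jg_N(z,x_j),
$$
where $g_N(z,x)$ is the Green's function with pole $x$. Letting $z\to\infty$ gives \eqref{coef}.

Suppose that $\varphi\in\mathcal W$ satisfies $\frac12\varepsilon_j\varphi(x_j)=\partial f/\partial x_j$ for all $j$. Write $\varphi=\sum c_kw_k'$. By \eqref{abel}, $df=\sum c_k\,d\alpha_k$ at the given point, so \eqref{norm} gives
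$$
\partial f/\partial\alpha_k=c_k=\int_{a_k}^{b_k}\varphi\,dx .
$$
For $f=u_N$ we can take $\varphi=2(g_N'+G)$. Then $c_k=2\int_{a_k}^{b_k}G\,dx$, and $|c_k|\le\Phi_k(2\mu_0)$. For $f=v_N$ we can take
$$
\varphi(x)=2G(x)\sum_j\frac{\varepsilon_j}{G'(x_j)(x_j-x)}=2p_0G_{-1,0}(x)-2p_1G_{1,0}(x).
$$
The second equality follows from \eqref{diff} and the identities $G_{1,0}=-p_1r_+(z,1)G$, $G_{-1,0}=-p_0r_-(z,-1)G$. It remains to note that $p_n\le1$, and that $G_{\pm1,0}$ is the Cauchy transform of a measure with variation at most $(\mu_0+\mu_{\pm1})/2$.
\end{proof}

The next formula for Haar measure is known; see \cite[Sect.~7]{VY}.

\begin{lemma}\label{haar}
With respect to $\bP$, the signs $\varepsilon_j$ are independent, symmetric, and independent of $(x_1,\dots,x_N)$. For $\cS\subset\{1,\dots,N\}$ and intervals $A_j\subset[a_j,b_j]$,
\begin{equation}\label{det}
\bP(x_j\in A_j,\ j\in\cS)=\det\Bigl[\int_{A_j}w_k'\,dx\Bigr]_{j,k\in\cS}.
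\end{equation}
\end{lemma}

\begin{proof}
For each choice of signs, the Jacobian of \eqref{abel} has modulus $2^{-N}|\det[w_k'(x_j)]|$. This determinant is a constant times a Vandermonde determinant divided by $\prod\sqrt{R(x_j)}$, so it has a constant sign on the product of the gaps. Its integral is $1$ by \eqref{norm}, so the sign is positive. Now integrate row by row. The rows $j\notin\cS$ become unit vectors.
\end{proof}

\section{The main estimate}

From now on $E$ is uniformly perfect. No constant in this section depends on $N$. The {\it triple} of an interval is the concentric interval three times as long.

\begin{lemma}\label{prod}
Let the gaps with indices in $\cS\subset\{1,\dots,N\}$ have pairwise disjoint triples, and let $e_j\in\{a_j,b_j\}$. Then for $0<\delta<1$,
$$
\bP(|x_j-e_j|\le\delta\ell_j,\ j\in\cS)\le(C_0\delta^{\gamma_0})^{\#\cS},
$$
where $C_0,\gamma_0>0$ depend only on $c_E$.
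\end{lemma}

\begin{proof}
The chosen gaps cut $E_N$ into pieces $F_0,\dots,F_n$, $n=\#\cS$, numbered from left to right. Order the columns in \eqref{det} in the same way, and subtract from each column the next one. The functions $w_k$ are then replaced by the harmonic measures $\omega_N(\cdot,F_i)$, $1\le i\le n$. Let $y_j$ be the point of the $j$-th gap at distance $\delta\ell_j$ from $e_j$. Up to a sign, the $j$-th row consists of the numbers
$$
\omega_N(y_j,F_i)-\chi_{F_i}(e_j),\qquad 1\le i\le n.
$$
The sum of their moduli is at most $2\omega_N(y_j,E_N\setminus F)$, where $F$ is the piece containing $e_j$. Since the triples are disjoint, $\dist(e_j,E_N\setminus F)\ge\ell_j$. By \eqref{beur}, the sum is at most $C_0\delta^{\gamma_0}$. A determinant does not exceed the product of the $l^1$ norms of its rows.
\end{proof}

The point of the next lemma is that $A$ is arbitrary.

\begin{lemma}\label{key}
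For every $A$ there are $s\ge2$ and $C$ such that
\begin{equation}\label{moment}
\bE\,\bigl(r|G(x+ir)|\bigr)^s\le Cr^A,\qquad x\in E_N,\quad 0<r\le1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi\xi(t)=\arg G(t+i0)$. Then $\xi=0$ for $t<-1$, $\xi=1$ for $t>1$, and $\xi=1/2$ a.e.\ on $E_N$. In a gap, $\xi=1$ on $(a_j,x_j)$ and $\xi=0$ on $(x_j,b_j)$. Put $\xi_0=\chi_{(x,\infty)}$. The exponential representation of Herglotz functions gives $\log((x-z)G(z))=\int(\xi-\xi_0)\frac{dt}{t-z}$, whence
\begin{equation}\label{exp}
r|G(x+ir)|=\exp\Bigl(-\int|\xi-\xi_0|\,\frac{|t-x|\,dt}{(t-x)^2+r^2}\Bigr)\le1.
\end{equation}
The integral of $|\xi-\xi_0|$ over the $j$-th gap is $|x_j-e_j|$, where $e_j$ is the end of the gap farther from $x$.

The set $E_N$ satisfies \eqref{up} with $c=c_E/8$ (see the Appendix). Let $r_i=(c/8)^{i-1}$, and let $i=1,\dots,m$ be the indices with $cr_i/2\ge r$. Then $m\ge c_1\log(1/r)-C$. Choose $y_i,y_i'\in E_N$ with
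$$
cr_i\le|y_i-x|\le r_i,\qquad c^2r_i/4\le|y_i'-y_i|\le cr_i/4,
$$
and let $I_i$ be the interval with ends $y_i,y_i'$. Its triple lies in $\{cr_i/2\le|t-x|\le2r_i\}$, and these sets are pairwise disjoint. Let $\eta_i$ be the mean value of $|\xi-\xi_0|$ on $I_i$. By \eqref{exp},
\begin{equation}\label{loss}
r|G(x+ir)|\le\exp\Bigl(-\frac{c^2}{16}\sum_{i=1}^m\eta_i\Bigr).
\end{equation}

If $|E_N\cap I_i|\ge|I_i|/2$, then $\eta_i\ge1/4$, and we put $\cS_i=\emptyset$. Otherwise the gaps of $E_N$ contained in $I_i$ have total length at least $|I_i|/2$. By the Vitali lemma, there is a family $\cS_i$ of them with disjoint triples and total length at least $|I_i|/18$. All gaps of $\cS=\bigcup\cS_i$ have disjoint triples. For $j\in\cS_i$ put $t_j=\ell_j/|I_i|$, so that $t_j\le1$ and $\sum_{j\in\cS}t_j\le m$.

Let $0<\delta<1$, and let $B_j$ be the indicator of the event $|x_j-e_j|\le\delta\ell_j$. A gap $j\in\cS_i$ with $B_j=0$ contributes at least $\delta t_j$ to $\eta_i$. Therefore
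$$
\sum_i\eta_i\ge\delta\Bigl(\frac m{18}-\sum_{j\in\cS}t_jB_j\Bigr).
$$
Given $\lambda>18$, fix $\delta$ so small that $C_0\delta^{\gamma_0}\le e^{-\lambda}$. Expanding the product below and applying Lemma \ref{prod} to each term, we get
$$
\bE\,e^{\lambda\sum t_jB_j}=\bE\prod_{j\in\cS}\bigl(1+(e^{\lambda t_j}-1)B_j\bigr)
\le\prod_{j\in\cS}\bigl(1+e^{-\lambda}(e^{\lambda t_j}-1)\bigr)\le e^{m}.
$$
So for $s=16\lambda/(c^2\delta)$ the left side of \eqref{moment} is at most $e^{-(\lambda/18-1)m}$. It remains to take $\lambda$ large.
\end{proof}

For a positive measure $\mu$ put $K_\gamma(\mu)=\sup_I\mu(I)/|I|^\gamma$, the supremum being over all intervals.

\begin{lemma}\label{sum}
Let $0<\gamma\le1/2$, and let $\mu$ be a measure on $[-1,1]$ that does not charge the gaps with indices in $\cS$. Then
$$
\sum_{k\in\cS,\ \ell_k\le\delta}\Phi_k(\mu)^2\le C_\gamma K_\gamma(\mu)^2\,\delta^{\gamma/2}.
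$$
\end{lemma}

\begin{proof}
Let $K=K_\gamma(\mu)$ and $M(x)=\int|t-x|^{-1}d\mu(t)$. If $x$ lies in one of our gaps at distance $y$ from its nearest end, then $M(x)\le CKy^{\gamma-1}$. Hence $\Phi_k\le CK\ell_k^\gamma$, and the points with $y<\eta$ contribute at most $CK\eta^\gamma$ to $\Phi_k$. At the other points $M(x)\le2\int(|t-x|+\eta)^{-1}d\mu(t)$. For $\eta\le1/2$ the integral of this bound over $[-1,1]$ is at most $CK\log(1/\eta)$.

There are at most $2^{m+1}$ gaps with $2^{-m}<\ell_k\le2^{1-m}$. Taking $\eta=2^{-(m+1)/\gamma}$, we see that the sum of $\Phi_k$ over these gaps is at most $CK(m+1)$. So the sum of $\Phi_k^2$ over them is at most $CK^2(m+1)2^{-m\gamma}$. Now sum over $m$.
\end{proof}

\begin{proposition}\label{trans}
For every $A>0$ there are $s\ge2$, $\gamma>0$ and $C$ such that $s\gamma=A$ and
\begin{equation}\label{holder}
\|f(\cdot+\beta)-f\|_{L^s(\bbT^\infty)}\le C\rho(\beta)^\gamma,\qquad\beta\in\bbT^\infty,
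\end{equation}
for $f=u_N$ and $f=v_N$, and all $N$.
\end{proposition}

\begin{proof}
Take $s$ from Lemma \ref{key} for the exponent $12A+2$. By \eqref{exp} we may increase $s$, so that $\tau=12A/s\le1/2$. If an interval $I$ of length $r\le1$ contains a point $x\in E_N$, then $\mu_0(I)\le2r|G(x+ir)|$. Summing over the dyadic intervals that meet $E_N$, we get
$$
\bE K_\tau(\mu_0)^s\le C\sum_{r=2^{-m}}r^{-1}\,r^{-\tau s}\,r^{12A+2}\le C.
$$
The same holds for $\mu_{\pm1}$, since $\bP$ is invariant under translations. By \eqref{grad} and Lemma \ref{sum},
\begin{equation}\label{tail}
\Bigl\|\Bigl(\sum_{\ell_k\le\delta}|\partial f/\partial\alpha_k|^2\Bigr)^{1/2}\Bigr\|_s\le C\delta^{\tau/4}.
\end{equation}
In particular, $\|\partial f/\partial\alpha_k\|_s\le C$ for every $k$.

We use the Poincar\'e inequality $\|F-\bE F\|_s\le C_s\|\,|\nabla F|\,\|_s$ on $\bbT^n$, whose constant does not depend on $n$. It follows from Pisier's inequality for Gaussian measure \cite[Theorem 2.2]{Pis}, because Lebesgue measure on $[0,1]$ is a Lipschitz image of the Gaussian one. Apply it in the variables $\alpha_k$ with $\ell_k\le\delta$. By \eqref{tail}, any translation in these variables changes $f$ by at most $C\delta^{\tau/4}$ in $L^s$.

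There are at most $2/\delta$ other variables, and for each of them $|\beta_k|_\bbT\le\rho(\beta)/\delta$. Hence
$$
\|f(\cdot+\beta)-f\|_s\le C\delta^{\tau/4}+C\delta^{-2}\rho(\beta).
$$
The choice $\delta=\rho(\beta)^{1/3}$ gives \eqref{holder} with $\gamma=\tau/12$.
\end{proof}

\section{Proof of the main theorem}

\subsection{Necessity}
The implication (i)$\Rightarrow$(ii) and the first inequality in b) follow from the next lemma. It is a quantitative form of gap labelling \cite{Bel}.

\begin{lemma}\label{label}
Let $J$ be almost periodic, with spectrum $E$ and density of states $\omega$. Then $\ell_k^4|n\omega_k|_\bbT\le C\rho_J(n)$ with an absolute constant $C$. Consequently $\rho_E^4\le C\rho_J$.
\end{lemma}

\begin{proof}
Let $n\ge1$, $\ell=\ell_k$ and $\epsilon=\rho_J(n)$. We may assume that $\epsilon\ell^{-4}$ is less than a small absolute constant. Let $\Pi$ be the projection onto the sites $\ge0$, and put
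$$
J'=S^{-n}JS^n,\qquad J''=J+\Pi(J'-J)\Pi .
$$
On the circle with diameter $[-2,(a_k+b_k)/2]$, the resolvents of $J,J',J''$ have norms at most $C/\ell$. Their commutators with $\Pi$ have Hilbert--Schmidt norms at most $C\ell^{-2}$. Let $P,P',P''$ be the Riesz projections for this circle.

The difference $J''-J$ lives on the sites $\ge0$. Up to a term of rank two, $J''-J'$ lives on the sites $<0$. All these terms have norms $O(\epsilon)$. So the resolvent identity gives the trace norm bounds
\begin{equation}\label{tn}
\|(1-\Pi)(P-P'')(1-\Pi)\|_1+\|\Pi(P'-P'')\Pi\|_1\le C\epsilon\ell^{-4}.
\end{equation}

Define an isometry $W$ by $W|m\rangle=|m\rangle$ for $m<0$ and $W|m\rangle=|m+n\rangle$ for $m\ge0$. The matrix $WJ''W^*+3(1-WW^*)$ differs from $J$ by finite rank, and its Riesz projection is $WP''W^*$. Hence $P-WP''W^*$ is a trace class difference of orthogonal projections, and its trace is an integer \cite{ASS}. This trace equals
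$$
\sum_{m<0}(P-P'')_{mm}+\sum_{0\le m<n}P_{mm}+\sum_{m\ge0}(P'-P'')_{mm}.
$$
Apply this and \eqref{tn} to all shifts of $J$. We find that $\sigma_t=\sum_{t\le m<t+n}P_{mm}$ is within $C\epsilon\ell^{-4}$ of an integer for every $t$. That integer does not depend on $t$, since $|\sigma_{t+1}-\sigma_t|\le\|P'-P\|\le C\epsilon\ell^{-2}$. The mean value of $\sigma_t$ is $n\omega_k$, and the lemma follows.
\end{proof}

\subsection{Passage to the limit}
This step does not use (ii).

\begin{lemma}\label{limit}
The functions $u_N$ and $v_N$ converge in $L^2(\bbT^\infty)$ to functions $u$ and $v$. Define $J(\alpha)$ by
\begin{equation}\label{J}
q_n=v(\alpha+n\bo),\qquad p_n=\Cap E\cdot e^{\frac12\left(u(\alpha+(n-1)\bo)-u(\alpha+n\bo)\right)} .
\end{equation}
Along a subsequence, $J_N(\alpha)\to J(\alpha)$ strongly for almost every $\alpha$. There is a Borel map $\pi$ such that $\pi(J(\alpha))=\alpha$ almost everywhere.
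\end{lemma}

\begin{proof}
We have $\bE u_N=0$ and $|v_N|\le1$. By \eqref{holder} and the Riesz criterion, both sequences are precompact in $L^2$. So it suffices to show that their Fourier coefficients converge.

By the Appendix, $g_N$ and $w_{k,N}$ converge uniformly to the corresponding functions $g$ and $w_{k,\infty}$ of $E$. By Lemma \ref{haar}, the law of the divisor of $J_N(\alpha)$ therefore converges to a law $\bP_\infty$ on $\prod_j([a_j,b_j]\times\{\pm1\})$. Under $\bP_\infty$ the signs are still independent and symmetric. The distribution function of $x_j$ is $w_{j,\infty}$, so $x_j$ is almost surely interior.

Since $h_k\le\int_{a_k}^{b_k}|g'|\,dx\le\Phi_k(\omega)$, Lemma \ref{sum} and \eqref{beur2} give $\sum h_k^2<\infty$. Consider the terms with $j>M$ in \eqref{abel} and \eqref{uv}, where $k\le M$. In $\alpha_k$ and in $u_N$ they are orthogonal, because of the signs. By \eqref{wk} and $g_N\le g$, their sum has $L^2$ norm at most $C_k(\sum_{j>M}h_j^2)^{1/2}$. In $v_N$ their sum is at most $\sum_{j>M}\ell_j$. These bounds do not depend on $N$.

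It follows that the same series for $N=\infty$ converge $\bP_\infty$--almost surely. Denote their sums at a divisor $\mathcal D$ by $\alpha(\mathcal D)$, $U(\mathcal D)$ and $V(\mathcal D)$. If $\mathcal D_N$ is the divisor of $J_N(\alpha)$, the same bounds show that
\begin{equation}\label{law}
(\mathcal D_N,\alpha,u_N,v_N)\to(\mathcal D,\alpha(\mathcal D),U(\mathcal D),V(\mathcal D))\quad\text{in law}.
\end{equation}
As $u_N$ and $v_N$ are bounded in $L^2$, their Fourier coefficients converge. This proves the first claim.

We have $\bo_N\to\bo$ and $\Cap E_N\to\Cap E$, and translations act continuously on $L^2$. By \eqref{coef}, the entries of $J_N(\alpha)$ converge in measure to those of $J(\alpha)$. Since $\|J_N\|\le1$, the second claim follows.

Along the subsequence, the functions $G$ converge locally uniformly in each gap, and their limit is strictly increasing there. So $x_j$ converges to a point determined by $J(\alpha)$, and almost surely this point is interior. The residue of $-1/G$ at $x_j$ then has a nonzero limit. The measures of the two Herglotz functions on the right of \eqref{split} converge weakly, and in the gap they consist of this single atom. So $\varepsilon_j$ is eventually constant, and its value is determined by $J(\alpha)$. Thus $\mathcal D_N$ converges to a divisor $\mathcal D(J(\alpha))$. By \eqref{law}, $\alpha=\alpha(\mathcal D(J(\alpha)))$ almost everywhere.
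\end{proof}

By Fatou's lemma, \eqref{holder} holds for $u$ and $v$, and \eqref{moment} holds for $J(\alpha)$ and $x\in E$. By strong convergence, the spectrum of $J(\alpha)$ lies in $\bigcap E_N=E$ for almost every $\alpha$.

\subsection{Almost periodicity}
Assume (ii). For each $j\ge0$ choose a $2^{-j}$--net $Z_j\subset\bbZ$ for $\rho_E$ with at most $C2^{jD}$ points. We prove a)--d), which also gives (i).

\begin{proof}[Proof of {\rm b)} and {\rm a)}]
Take $s,\gamma$ from Proposition \ref{trans} with $s\gamma>2D$, and fix $0<\gamma_1<\gamma-2D/s$. Let $f$ be $u$ or $v$, and put $X_n=f(\alpha+n\bo)$. Define
$$
Y_j=\max\{|X_n-X_{n'}|:\ n,n'\in Z_j\cup Z_{j+1},\ \rho_E(n-n')\le2^{2-j}\}.
$$
By \eqref{holder}, $\|Y_j\|_s\le C2^{j(2D/s-\gamma)}$. So $\sum2^{j\gamma_1}Y_j<\infty$ almost everywhere.

Let $n_j\in Z_j$ be a point nearest to $n$. Then $X_{n_j}\to X_n$ almost everywhere, because $\sum_j\|X_{n_j}-X_n\|_s<\infty$. If $\rho_E(n-n')\le2^{-j}$, it follows that $|X_n-X_{n'}|\le Y_j+2\sum_{i\ge j}Y_i$. Thus, for almost every $\alpha$,
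$$
|X_n-X_{n'}|\le C(\alpha)\rho_E(n-n')^{\gamma_1}\qquad\text{for all }n,n'\in\bbZ .
$$
In particular, $u(\alpha+n\bo)$ is bounded in $n$. Now \eqref{J} gives $\rho_J\le C\rho_E^{\gamma_1}$ and the bounds on the products in a).

So $J=J(\alpha)$ is almost periodic. Let $\nu$ be its density of states; it is supported on $E$. By the Thouless formula \cite[Ch.~5]{Te}, the Lyapunov exponent is
$$
\int\log|z-t|\,d\nu(t)-\log\Cap E\ge0,\qquad z\in\bbC .
$$
Integrating against $\nu$ we get $\iint\log|z-t|\,d\nu\,d\nu\ge\log\Cap E$. Since the equilibrium measure is unique, $\nu=\omega$. Hence the Lyapunov exponent is $g$, and the spectrum contains $\operatorname{supp}\omega=E$. Lemma \ref{label} completes b).
\end{proof}

\begin{proof}[Proof of {\rm c)}]
Apply \eqref{moment} with $A=2D/\gamma_1+3$, and let $s$ be the corresponding exponent. For $r=2^{-j}$ choose an $r$--net in $E$ with at most $C/r$ points, and an $r^{2/\gamma_1}$--net in $(\bbZ,\rho_E)$ with at most $Cr^{-2D/\gamma_1}$ points. By Chebyshev's inequality, the probability that
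$$
r|G_{nn}(x+ir)|>r^{1/s}
$$
for some $x$ and $n$ in these nets is at most $Cr^{-1-2D/\gamma_1}r^{A-1}=Cr$. By the Borel--Cantelli lemma, almost surely this happens for only finitely many $j$.

By b) and the resolvent identity, replacing $n$ by a nearest point of the net changes $rG_{nn}(x+ir)$ by at most $C(\alpha)r$. Therefore
$$
\mu_n([x-2r,x+2r])\le5r|G_{nn}(x+ir)|\le C(\alpha)r^{1/s}
$$
for all $n\in\bbZ$, all $j$, and all $x$ in the net. This is the estimate in c), with the final $\gamma=\min(\gamma_1,1/s)$. It persists under limits, so it holds in the whole hull.
\end{proof}

\begin{proof}[Proof of {\rm d)}]
Injectivity follows from Lemma \ref{limit}. By b), the map $n\bo\mapsto S^{-n}J(\alpha)S^n$ extends to a homeomorphism $h\mapsto J_\alpha(h)$ of $H$ onto the hull. For fixed $h$ we have $J_\alpha(h)=J(\alpha+h)$ for almost every $\alpha$, since translations are continuous in $L^2$. By Fubini's theorem we may choose $\cA$ so that, for each $\alpha\in\cA$,
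$$
J_\alpha(h)=J(\alpha+h)\quad\text{and}\quad\pi(J_\alpha(h))=\alpha+h\qquad\text{for almost every }h\in H.
$$
If $\alpha'-\alpha\in H$, the first relation shows that the two hulls meet, so they coincide. Conversely, if they coincide, then $J_{\alpha'}(h)=J_\alpha(h+h_0)$ for some $h_0\in H$ and all $h$. The second relation then gives $\alpha'=\alpha+h_0$.
\end{proof}

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{poly}]
Let $U_m=T_m\circ\dots\circ T_1$, $D_m=d_1\cdots d_m$, $E^{(m)}=U_m^{-1}[-1,1]$ and $E^{(0)}=[-1,1]$. The Green's function of $E^{(m)}$ is $g^{(m)}=D_m^{-1}g^{(0)}\circ U_m$. On $E^{(m-1)}$ the polynomial $U_m$ is bounded by a constant independent of $m$. By the maximum principle,
$$
0\le g^{(m)}-g^{(m-1)}\le C/D_m .
$$
Hence $g^{(m)}\to g$ uniformly, $E$ is regular, and $g\le2C/D_m$ on $E^{(m-1)}$.

The ends of the gaps of $E^{(m)}$ belong to $E$. So each gap of $E$ has a {\it generation} $m$: it is a gap of $E^{(m)}$ and lies in $E^{(m-1)}$. Its height is at most $2C/D_m$. Its label belongs to $D_m^{-1}\bbZ$, because for $l\ge m$ each branch of $U_m^{-1}$ carries the mass $1/D_m$ of the equilibrium measure of $E^{(l)}$.

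Distinct gaps have distinct labels in $(0,1)$, so Lemma \ref{john} shows that $E$ is uniformly perfect. By \eqref{lh},
$$
\rho_E(n)\le C/D_{m+1}\qquad\text{for }n\in D_m\bbZ .
$$
So $\bbZ$ is covered by $C/\epsilon$ balls of radius $\epsilon$, and (ii) holds. By b), $J(\alpha)$ is within $C(\alpha)D_{m+1}^{-\gamma}$ of a matrix of period $D_m$. If all critical values lie outside $[-1,1]$, then every fraction $j/D_m\in(0,1)$ is a label, and $H\simeq\bbI$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{qp}]
Write $|\phi|$ for the distance from $\phi\in\bbT^r$ to $0$. If the condition holds, we may assume $\gamma\le1$, and then
$$
\rho_E(n)\le C\sup_k|m_k|^{-\gamma}\min(1,|m_k|\,|n\theta|)\le C|n\theta|^\gamma .
$$
So (ii) holds. By b), the coefficients of $J(\alpha)$ are H\"older functions of $n\theta$, and they extend to $\bbT^r$. By a), $P>0$ and the Lyapunov exponent vanishes on $E$.

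Conversely, Lemma \ref{label} gives $\ell_k^4|n\omega_k|_\bbT\le C|n\theta|^\gamma$. Hence $n\theta\mapsto n\omega_k$ extends to a character $\langle m_k,\cdot\rangle$ of $\bbT^r$, and $\ell_k^4|\langle m_k,\phi\rangle|_\bbT\le C|\phi|^\gamma$ for all $\phi$. Take $\phi$ with $\langle m_k,\phi\rangle=1/2$ and $|\phi|\le C/|m_k|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{comb}]
Remove from the half--strip $\{0<\operatorname{Re}\zeta<\pi,\ \operatorname{Im}\zeta>0\}$ vertical slits with bases $\pi(m\theta\bmod1)$ and heights $H_m$. The normalized conformal map $\Theta$ of the upper half--plane onto this comb defines a regular set $E$ with convex hull $[-1,1]$, with these labels and heights, and with $\operatorname{Im}\Theta=g$ \cite{EY,And}. For $m\ne m'$ we have
$$
\min(H_m,H_{m'})\le\frac{2C}{|m-m'|}\le C'|(m-m')\theta|_\bbT,\qquad H_m\le C'|m\theta|_\bbT .
$$
By Lemma \ref{john}, $E$ is uniformly perfect. By \eqref{lh}, Corollary \ref{qp} applies.

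Now let $H_m\ge c/|m|$ and suppose that $|E|>0$. The derivative $\Theta'$ is a constant multiple of a Herglotz function. So it has a finite nonzero angular limit at some $x\in E$. The comb then contains truncated cones of every opening less than $\pi$ with vertex at the real point $\Theta(x)$. But if $M$ is a continued fraction denominator of $\theta$, there is a slit of height at least $c/M$ within distance $C/M$ of $\Theta(x)$. This contradiction shows that $|E|=0$, and c) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fib}]
The spectrum $\Sigma$ is a dynamically defined Cantor set \cite[Theorem 1.1]{DGY}, so it is uniformly perfect by bounded distortion. The Lyapunov exponent vanishes on $\Sigma$ \cite{Su}, so the density of states is the equilibrium measure. After an affine change of variable, Corollary \ref{qp} applies once we show that a gap of length $\ell$ has label $m\theta\bmod1$ with $|m|\le C\ell^{-4}$.

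Consider the words $W_0=0$, $W_1=\lambda$, $W_{j+1}=W_jW_{j-1}$, of lengths $F_j$. Let $L_j$ be the Schr\"odinger matrix on the cycle $\bbZ/F_j\bbZ$ with potential $W_j$. For large $j$, the word $W_{j-1}$ is a prefix of $W_j$. This has two consequences.

First, every subword of length at most $F_{j-1}$ of the cyclic word $W_j$ occurs in $W_{j+1}$, hence in the Fibonacci potential. Multiplying an eigenvector of $L_j$ by a suitably placed tent function, we see that the spectrum of $L_j$ lies within $C/F_j$ of $\Sigma$.

Second, the subwords of length at most $F_{j-1}$ of the cyclic word $W_{j+1}$ are, with multiplicities, those of the cyclic words $W_j$ and $W_{j-1}$. Therefore
\begin{equation}\label{add}
\tr Q(L_{j+1})=\tr Q(L_j)+\tr Q(L_{j-1})\qquad\text{if }\deg Q\le F_{j-1}/3 .
\end{equation}

Let $k$ be the first index with $F_k\ge C_1\ell^{-2}$, where $C_1$ is large. For $j\ge k-1$ the middle half of the gap contains no eigenvalue of $L_j$. Let $N_j$ be the number of eigenvalues to the left of it. By Jackson's theorem, there is a polynomial $Q$ as in \eqref{add} that, on the three spectra, is within $C(\ell F_j)^{-2}$ of $1$ to the left of this middle half and of $0$ to the right. Since $CF_j(\ell F_j)^{-2}<1$, we get $N_{j+1}=N_j+N_{j-1}$ for $j\ge k$.

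Thus $\theta^j(N_j+\theta N_{j-1})$ is constant for $j\ge k$, while $\theta^j(F_j+\theta F_{j-1})=1$. The label is therefore
$$
\lim_{j\to\infty}N_j/F_j=\theta^k(N_k+\theta N_{k-1}).
$$
Both factors lie in $\bbZ+\theta\bbZ$ and have coefficients $O(F_k)$. Hence $|m|\le CF_k^2\le C\ell^{-4}$.
\end{proof}

\section{Concluding remarks}

\subsection{Random Dirichlet data}
The proof gives a direct recipe. Choose one point in each gap according to \eqref{det}, with the harmonic measures of $E$, and choose the signs independently. Under (ii), these are almost surely the Dirichlet data of an almost periodic matrix with spectrum $E$.

\subsection{What is not proved}
Theorem \ref{main} does not describe the matrices outside the family $\{J(\alpha)\}_{\alpha\in\cA}$, and such matrices exist. The matrix of the balanced measure on the Julia set of a sufficiently expanding polynomial has $p_0=0$ \cite{PVY}, whereas $\inf p_n>0$ in our family. For the same reason the theorem does not address Bellissard's question about that particular matrix. We also do not know whether uniform perfectness can be replaced by H\"older continuity of $g$.

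\section{Appendix}

We collect the facts from potential theory that were used above.

If $E$ satisfies \eqref{up}, then $E_N$ satisfies it with the constant $c_E/8$. Indeed, let $x$ lie in a filled gap of length $\ell$. For $r\le4\ell/c_E$, use a point of the closed gap at distance $\min(r,\ell/2)$ from $x$. For larger $r$, apply \eqref{up} with radius $r/2$ at an end of the gap.

A uniformly perfect set satisfies the capacity density condition \cite{Pom}, and this implies a power decay of harmonic measure \cite{Anc}. Thus, with $C$ and $\gamma_0>0$ depending only on $c_E$,
\begin{equation}\label{beur}
\omega_N\bigl(z,\{t\in E_N:|t-x|\ge r\}\bigr)\le C\bigl(|z-x|/r\bigr)^{\gamma_0},\qquad x\in E_N,\quad r\le2,
\end{equation}
where $\omega_N(z,\cdot)$ is harmonic measure in $\bar\bbC\setminus E_N$. Likewise $E$ is regular, $\operatorname{supp}\omega=E$, and $g(z)\le C\dist(z,E)^{\gamma_0}$ near $E$. By Jensen's formula,
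\begin{equation}\label{beur2}
\omega(I)\le C|I|^{\gamma_0}.
\end{equation}

In the unit disc, $g(z)\ge|\operatorname{Im}z|/2$, by comparison with the Green's function of $[-1,1]$. The mean value property on the disc with diameter $[a_k,b_k]$ gives
\begin{equation}\label{lh}
\ell_k\le Ch_k .
\end{equation}

On the circle with diameter $[(a_k+b_k)/2,2]$ we have $g_N\ge g_k\ge1/C_k$ for all $k\le N\le\infty$. By the maximum principle, $1-w_{k,N}\le C_kg_N$ inside this circle and $w_{k,N}\le C_kg_N$ outside it. Hence
\begin{equation}\label{wk}
|w_{k,N}(x)-w_{k,N}(a_j)|\le C_kh_j,\qquad x\in[a_j,b_j],\quad j\ne k.
\end{equation}
The maximum principle in $\bar\bbC\setminus E_N$ now gives
$$
0\le g-g_N\le\max_{j>N}h_j,\qquad|w_{k,\infty}-w_{k,N}|\le C_k\max_{j>N}h_j .
$$
The right sides tend to zero. In particular, $\Cap E_N\to\Cap E$ and $\bo_N\to\bo$.

The last lemma is a form of Andrievskii's description of uniformly perfect sets by their combs \cite[Sect.~2.2]{And}.

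\begin{lemma}\label{john}
Let $E$ be regular, and suppose that
$$
\min(h_j,h_k)\le C|\omega_j-\omega_k|\quad(j\ne k),\qquad h_k\le C\min(\omega_k,1-\omega_k).
$$
Then $E$ is uniformly perfect.
\end{lemma}

\begin{proof}
Suppose that $x\in E$ and that $E$ misses the annulus $r<|z-x|<R$, where $4r\le R\le1$. Let $a=\omega([x-r,x+r])$; then $a>0$ by regularity. By Jensen's formula, the mean of $g$ on the circle $|z-x|=R/2$ is at least $a\log(R/2r)$. By Harnack's inequality,
$$
g(x\pm R/2)\ge c\,a\log(R/2r).
$$
The points $x\pm R/2$ lie in two components of $\bbR\setminus E$, at least one of which is bounded. Their labels differ by $a$, if the unbounded components are given the labels $0$ and $1$. So the hypothesis bounds $R/r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} G.~Alpan, {\em Orthogonal polynomials on Cantor sets of zero Lebesgue measure}, arXiv:1610.07660.

\bibitem{Anc} A.~Ancona, {\em On strong barriers and an inequality of Hardy for domains in $\bbR^n$}, J. London Math. Soc. (2) {\bf34} (1986), 274--290.

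\bibitem{And} V.~V.~Andrievskii, {\em Constructive function theory on sets of the complex plane through potential theory and geometric function theory}, Surv. Approx. Theory {\bf2} (2006), 1--52.

\bibitem{ASS} J.~Avron, R.~Seiler, B.~Simon, {\em The index of a pair of projections}, J. Funct. Anal. {\bf120} (1994), 220--237.

\bibitem{BGH} M.~F.~Barnsley, J.~S.~Geronimo, A.~N.~Harrington, {\em Almost periodic Jacobi matrices associated with Julia sets for polynomials}, Comm. Math. Phys. {\bf99} (1985), 303--317.

\bibitem{Bel} J.~Bellissard, {\em Gap labelling theorems for Schr\"odinger operators}, in: From Number Theory to Physics, Springer, 1992, 538--630.

\bibitem{BBM} J.~Bellissard, D.~Bessis, P.~Moussa, {\em Chaotic states of almost periodic Schr\"odinger operators}, Phys. Rev. Lett. {\bf49} (1982), 701--704.

\bibitem{CSZ} J.~S.~Christiansen, B.~Simon, M.~Zinchenko, {\em Finite gap Jacobi matrices, I. The isospectral torus}, Constr. Approx. {\bf32} (2010), 1--65.

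\bibitem{DG} D.~Damanik, M.~Goldstein, {\em On the inverse spectral problem for the quasi-periodic Schr\"odinger equation}, Publ. Math. IH\'ES {\bf119} (2014), 217--401.

\bibitem{DGY} D.~Damanik, A.~Gorodetski, W.~Yessen, {\em The Fibonacci Hamiltonian}, Invent. Math. {\bf206} (2016), 629--692.

\bibitem{DLS} D.~Damanik, L.~Li, N.~Strungaru, {\em Almost periodicity properties arising from the Sodin--Yuditskii theory}, arXiv:2610.36403.

\bibitem{ELY} B.~Eichinger, M.~Luki\'c, P.~Yuditskii, {\em On point spectrum of Jacobi matrices generated by iterations of quadratic polynomials}, arXiv:2405.19470.

\bibitem{EY} A.~Eremenko, P.~Yuditskii, {\em Comb functions}, Contemp. Math. {\bf578} (2012), 99--118.

\bibitem{Kn} O.~Knill, {\em Isospectral deformations of random Jacobi operators}, Comm. Math. Phys. {\bf151} (1993), 403--426.

\bibitem{KS} H.~Kr\"uger, B.~Simon, {\em Cantor polynomials and some related classes of OPRL}, J. Approx. Theory {\bf191} (2015), 71--93.

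\bibitem{Man} G.~Mantica, {\em Numerical computation of the isospectral torus of finite gap sets and of IFS Cantor sets}, arXiv:1503.03801.

\bibitem{PVY} F.~Peherstorfer, A.~Volberg, P.~Yuditskii, {\em Limit periodic Jacobi matrices with a singular continuous spectrum and the renormalization of periodic matrices}, arXiv:math-ph/0510019.

\bibitem{Pis} G.~Pisier, {\em Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. {\bf1206}, Springer, 1986, 167--241.

\bibitem{Pom} Ch.~Pommerenke, {\em Uniformly perfect sets and the Poincar\'e metric}, Arch. Math. {\bf32} (1979), 192--199.

\bibitem{Pos} J.~P\"oschel, {\em Examples of discrete Schr\"odinger operators with pure point spectrum}, Comm. Math. Phys. {\bf88} (1983), 447--463.

\bibitem{SY} M.~Sodin, P.~Yuditskii, {\em Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions}, J. Geom. Anal. {\bf7} (1997), 387--435.

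\bibitem{Su} A.~S\"ut\H o, {\em Singular continuous spectrum on a Cantor set of zero Lebesgue measure for the Fibonacci Hamiltonian}, J. Statist. Phys. {\bf56} (1989), 525--531.

\bibitem{Te} G.~Teschl, {\em Jacobi Operators and Completely Integrable Nonlinear Lattices}, Amer. Math. Soc., 2000.

\bibitem{VY} A.~Volberg, P.~Yuditskii, {\em Kotani--Last problem and Hardy spaces on surfaces of Widom type}, Invent. Math. {\bf197} (2014), 683--740.

\end{thebibliography}
\end{document}
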